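\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\pE}{\widetilde{\mathbb E}}
\newcommand{\rE}{\mathbb E}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{Hierarchical Clustering for Arbitrary Cost Functions\\ via Replicas and Reflecting Walks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Dasgupta's generalized objective charges each edge a function $f$ of the size of the smallest cluster containing it. Charikar and Chatziafratis approximate it within $O(c_f\sqrt{\log n})$, where $c_f$ depends on the growth of $f$ and can be infinite. For arbitrary $f$ the problem contains the task of cutting a graph into many small parts, where the best published ratio is $O(\log n)$.

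We give a randomized quasi-polynomial time algorithm that outputs one tree which is an $O(\log^{2/3}n)$-approximation for every nondecreasing $f$ simultaneously. It rests on $O(\log^{2/3}t)$-approximations for two basic problems: partitioning into parts of size at most $t$, and small-set expansion with a factor $3$ slack in size. The main step rounds a linear program of polylogarithmic degree. It loses a factor $O(h)$ in cost and produces parts of size $O(t^{1+1/h})$. The rounding intersects independent copies of the fractional solution and runs a reflecting random walk inside the intersection.
\end{abstract}

\section{Introduction}

A hierarchical clustering of a similarity graph $G=(V,E,w)$ on $n$ vertices is a rooted tree $T$ whose leaves are the vertices. Each node stands for the cluster of leaves below it. For an edge $e$, let $\ell_T(e)$ be the size of the smallest cluster containing both endpoints. Dasgupta~\cite{Das16} proposed to minimize $\sum_e w_e\ell_T(e)$, so that similar points are separated late. He also considered
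\begin{equation}\label{eq:obj}
\cost_f(T)=\sum_{e\in E}w_e\,f(\ell_T(e)).
\end{equation}
We allow every nondecreasing $f\ge0$.

The function $f$ decides which cluster sizes matter, and an extreme choice gives a classical problem. Suppose $f$ jumps from $0$ to $1$ between $t$ and $t+1$. Then the minimum of \eqref{eq:obj} is
\[
\OPT(t)=\text{least weight cut by a partition into parts of size at most }t.
\]
The version that asks for a single part is \emph{small-set expansion},
\[
\phi(t)=\min_{0<|S|\le t}\frac{w(\partial S)}{|S|},
\]
where $\partial S$ is the set of edges leaving $S$. If $t$ is a constant fraction of $n$ and some slack in size is allowed, semidefinite programming approximates both within $O(\sqrt{\log n})$. At $t=\sqrt n$, the published semidefinite roundings lose $O(\log n)$, just as linear programming does. This paper goes below that bound for all $t$.

\subsection{Related Work}

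For the linear cost, Charikar and Chatziafratis~\cite{CC17} showed that recursive sparsest cut loses only a constant factor beyond its cut routine; see also~\cite{CKMM19}. Together with~\cite{ARV09} this gives $O(\sqrt{\log n})$. Roy and Pokutta~\cite{RP17} obtained $O(\log n)$ from a linear program. For \eqref{eq:obj}, the ratio in~\cite{CC17} is $O(c_f\sqrt{\log n})$, with $c_f=\max_r f(r)/(f(r/2)-f(r/4))$. This factor has order $\log n$ for logarithmic $f$ and is infinite for step functions.

Partitioning into small parts has had a bicriteria $O(\log n)$-approximation since the work of Even, Naor, Rao and Schieber~\cite{ENRS99}. Lee~\cite{Lee19} approximates $\OPT(t)$ within $O(\log t)$ with no slack. Krauthgamer, Naor and Schwartz~\cite{KNS09} obtain a bicriteria ratio $O(\sqrt{\log n\log k})$ for $k=n/t$. For small-set expansion, R\"acke's trees~\cite{Rac08} give $O(\log n)$, and Bansal et al.~\cite{BFK14} give $O(\sqrt{\log n\log k})$ with slack $1+\varepsilon$. We know of no published $o(\log n)$ ratio for either problem at $t=\sqrt n$, in polynomial or quasi-polynomial time.

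Random walks give guarantees of a different kind. If a set of volume $t$ has conductance $\phi$, one can find a set of volume $O(t^{1+\varepsilon})$ and conductance $O(\sqrt{\phi/\varepsilon})$~\cite{ABS15,KL12,OT12}. Because of the square root, this gives no bounded ratio for small $\phi$.

On the negative side, constant factors for the linear cost are ruled out by the Small Set Expansion Hypothesis~\cite{CC17,RP17}. Two recent preprints show that uniform sparsest cut is NP-hard to approximate within any constant~\cite{Ope26a}, and that its standard SDP has gap $(\log n)^{1/2-o(1)}$~\cite{Ope26b}.

\subsection{Our results and structure of the paper}

Weights are nonnegative integers. \emph{Quasi-polynomial time} means expected time $n^{O(\log^6n)}$ times a polynomial in the input length. Our algorithms are randomized, but their guarantees always hold.

Our main result (Theorem~\ref{thm:hc}) computes in quasi-polynomial time one tree $T$ such that
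\[
\cost_f(T)\le O(\log^{2/3}n)\cdot\min_{T'}\cost_f(T')
\quad\text{for every nondecreasing }f\ge0.
\]
Section~\ref{sec:round} proves the rounding theorem behind it. Section~\ref{sec:part} combines that theorem with the SDP rounding of~\cite{KNS09}. For $t\ge2$ we obtain a set of size at most $3t$ and expansion $O(\log^{2/3}t)\,\phi(t)$ (Theorem~\ref{thm:slack}). We also obtain a partition into parts of size at most $t$ that cuts weight $O(\log^{2/3}t)\,\OPT(t)$ (Theorem~\ref{thm:exact}). Section~\ref{sec:hc} builds the tree, and Section~\ref{sec:concl} lists open questions. The results we cite are stated in Appendix~\ref{app:prelim}, and two proofs are deferred to Appendix~\ref{app:proofs}.

The running time is not polynomial. For the linear cost, the ratio $O(\sqrt{\log n})$ of~\cite{CC17} remains better than ours.

The main idea is to treat a fractional solution as a random partition that can be inspected at only polylogarithmically many places. We overlay $q$ independent copies of it, which we call \emph{replicas}. This multiplies the cost by at most $q$. It also raises to the power $q$ the probability that two vertices stay together, so a typical part of the overlay lies in an explicit set of size $t^{1+O(1/q)}$. If every part could elect one of its members as leader, each vertex would have an explicit distribution over nearby leaders, and correlated sampling would finish the job.

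The election must use few inspections. We let each vertex run a random walk that is reflected at the boundary of its part. The walk need not mix: reversibility alone shows that typical neighbors soon have almost the same distribution of endpoints. Very short, very heavy edges need separate care. We group their endpoints into cells and make the election depend only on the cell and the part.

Several ingredients are borrowed. Powering inner products is standard in SDP rounding~\cite{CMM06}. Our linear program is of Sherali--Adams type~\cite{SA90}, and O'Donnell and Schramm~\cite{OS19} used tree-indexed walks to reason about such programs. The estimate for the walk adapts the martingale proof of the Carne--Varopoulos bound~\cite{Car85,Pey08}. We also use the partitions of~\cite{CKR04}, the correlated sampling of~\cite{KT02}, the round-or-cut method of~\cite{CFLP00}, a minimum-cut repair in the spirit of~\cite{AL08}, and the doubling technique of~\cite{LNRW10}.

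\section{Rounding a Spreading Metric with Replicas}\label{sec:round}

Assume $n\ge2$, fix $1\le t\le n$, and put $L=\lceil\log_2 4t\rceil\ge2$. Let $h$ be an integer with $1\le h\le L$. We use $q=h+2$ replicas.

A \emph{kernel} is a symmetric rational $V\times V$ matrix $K$ with unit diagonal. We write
\[
d(u,v)=1-K_{uv},\qquad \cost(K)=\sum_{uv\in E}w_{uv}\,d(u,v).
\]
A partition $\mathcal P$ gives the kernel $\sum_{C\in\mathcal P}\one_C\one_C^\top$, whose cost is the weight cut by $\mathcal P$. A \emph{refutation} of $K$ is a matrix $M$ such that $\langle M,K\rangle<0$, while $\langle M,\one_C\one_C^\top\rangle\ge0$ whenever $|C|\le t$. Given a kernel, we will either refute it or round it.

\subsection{Writing the LP}

Each matrix $\one_C\one_C^\top$ with $|C|\le t$ is positive semidefinite and satisfies
\begin{equation}\label{eq:basic}
K_{uv}\ge0,\qquad K_{uv}+K_{vz}\le K_{vv}+K_{uz},\qquad \sum_vK_{uv}\le tK_{uu}.
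\end{equation}
If our kernel violates one of these conditions, we have a refutation. So assume it satisfies all of them. Then $d$ is a pseudometric with values in $[0,1]$, and balls of radius $1/2$ have at most $2t$ points.

\begin{claim}\label{cl:cells}
Let $\Delta=1/(qL)$. In expected polynomial time we can partition $V$ into \emph{cells} of diameter at most $\Delta$, so that the set $F$ of edges between cells has weight $W=O(qL^2)\,\cost(K)$.
\end{claim}
\begin{proof}
See Appendix~\ref{app:proofs}.
\end{proof}

If $W=0$ we return the cells, which have size at most $2t$. Otherwise, let $A(v)$ be the cell of $v$, and let $\mu(v)$ be $W/n$ plus the weight of the edges of $F$ at $v$. Thus $\mu$ is positive and $\mu(V)=3W$.

We describe a set $C\subseteq V$ by two numbers per vertex. The first is $x_v=\one_C(v)$. The second is $p_v$: on each cell $A$, the vector $p$ is the distribution proportional to $\mu$ on $A\cap C$, or on $A$ if $A\cap C$ is empty. For all $a,b,v$ in a common cell $A$, these numbers satisfy the following \emph{axioms}:
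\begin{align}
x_v^2&=x_v, & \textstyle\sum_{a\in A}p_a&=1,\label{ax:1}\\
x_v\,p_a(1-x_a)&=0,\label{ax:2}\\
x_ax_b\bigl(\mu(b)p_a-\mu(a)p_b\bigr)&=0.\label{ax:3}
\end{align}
From now on $x_v$ and $p_v$ are formal variables. We call $x_v$, $1-x_v$ and $p_v$ \emph{literals}.

Let $R=\lceil L^4\ln n\rceil$ and $D=cqR$, where $c$ is a large absolute constant. The LP asks for a linear functional $\pE$ on polynomials of degree at most $D$ with three properties.
\begin{enumerate}
\item It is nonnegative on products of at most $D$ literals.
\item It vanishes on all multiples of the axioms that have degree at most $D$.
\item $\pE[x_ux_v]=K_{uv}$ for all $u,v$.
\end{enumerate}
The LP has size $n^{O(D)}$. Note that $\pE[1]$ is not normalized, whereas $\pE[x_v]=1$ for every $v$.

The first two properties define a polyhedral cone, which contains evaluation at every set $C$. If the LP is infeasible, duality gives a matrix $M$ with $\langle M,K\rangle<0$ such that $\sum M_{uv}\pE[x_ux_v]\ge0$ throughout this cone. This $M$ is a refutation. So assume that we have a solution $\pE$.

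\subsection{Sampling from the intersection of the replicas}

Take $q$ copies $(x^i,p^i)$ of the variables. Define a linear functional $\rE$ by $\rE[\prod_im_i]=\prod_i\pE[m_i]$, where $m_i$ is a monomial of degree at most $D$ in the $i$th copy.

We write $P\equiv Q$ if $P-Q$ is a sum of multiples of axioms. We write $P\succeq Q$ if, modulo such multiples, $P-Q$ is a nonnegative combination of products of literals. These relations imply $\rE P=\rE Q$ and $\rE P\ge\rE Q$ respectively, provided their derivations have degree at most $D$ in each copy. Every relation below is built by multiplying $O(R)$ relations of degree $O(q)$ in each copy. Our choice of $D$ therefore suffices, and we do not mention degrees again.

The polynomial $J_v=\prod_{i=1}^qx_v^i$ indicates that $v$ lies in the intersection $J$ of the replicas. We have $J_v^2\equiv J_v$. The identity $1-J_v=\sum_i(1-x_v^i)\prod_{j<i}x_v^j$ gives
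\begin{equation}\label{eq:union}
0\preceq1-J_v\preceq\sum_{i=1}^q(1-x_v^i).
\end{equation}
Moreover,
\begin{equation}\label{eq:mom}
\rE[J_v]=1,\qquad \rE[J_uJ_v]=K_{uv}^q,\qquad \rE[J_u(1-J_v)]\le q\,d(u,v).
\end{equation}

Next we sample a vertex of $A\cap J$. Put $p_a^0=\mu(a)/\mu(A)$ for $a\in A$. Informally, we draw one vertex from each of $p^0,p^1,\dots,p^q$ and keep the first that lies in $J$. Formally, define
\[
\gamma_A^i=1-\sum_{a\in A}p_a^iJ_a,\qquad
\sigma_a=J_a\sum_{i=0}^qp_a^i\prod_{j<i}\gamma_A^j,\qquad
s_A=\sum_{a\in A}\sigma_a .
\]
These stand for the probabilities that trial $i$ fails, that $a$ is returned, and that the sampler succeeds.

\begin{claim}\label{cl:sampler}
For all $a,b,v$ in a cell $A$:
\begin{enumerate}
\item[(i)] $\sigma_a\succeq0$ and $1-s_A\succeq0$;
\item[(ii)] $\mu(b)J_b\,\sigma_a\equiv\mu(a)J_a\,\sigma_b$;
\item[(iii)] $\rE[J_v(1-s_A)]\le L^{-2}$.
\end{enumerate}
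\end{claim}
\begin{proof}
By \eqref{ax:1}, $\gamma_A^i\equiv\sum_ap_a^i(1-J_a)$, so $0\preceq\gamma_A^i\preceq1$. Telescoping gives $1-s_A=\prod_{i=0}^q\gamma_A^i$, and (i) follows.

For (ii), it suffices that $J_aJ_b(\mu(b)p_a^i-\mu(a)p_b^i)\equiv0$ for each $i$. This is \eqref{ax:3} when $i\ge1$, and is immediate when $i=0$.

For (iii), the point is that a failure needs two different replicas to split the cell. Apply \eqref{eq:union} to trial $0$, and in the $j$th term keep only trial $j$ among the other trials:
\[
1-s_A\preceq\sum_{j=1}^q\sum_{b\in A}p_b^0\,(1-x_b^j)\,\gamma_A^j .
\]
Apply \eqref{eq:union} to trial $j$. Axiom \eqref{ax:2} removes the term of replica $j$ itself:
\[
J_v\gamma_A^j\preceq J_v\sum_{k\ne j}\sum_{a\in A}p_a^j\,(1-x_a^k).
\]
Since $\rE$ factors over the replicas,
\[
\rE[J_v(1-s_A)]\le\sum_{j\ne k}\ \sum_{a,b\in A}p_b^0\;\pE[x_v(1-x_b)p_a]\;\pE[x_v(1-x_a)].
\]
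The last factor is $d(v,a)\le\Delta$. Summing the middle factor over $a$ gives $d(v,b)\le\Delta$. The total is at most $q^2\Delta^2=L^{-2}$.
\end{proof}

The square of $\Delta$ is essential. The failure probability will be multiplied by $W$, whose bound already contains a factor $1/\Delta$.

\subsection{The reflecting walk}

An \emph{arc} is an ordered pair $e=(a,b)$ with $ab\in F$. Its reverse is $\bar e=(b,a)$. Informally, a step from $u$ samples a vertex $a$ in the cell of $u$, chooses an arc $(a,b)$ with probability $w_{ab}/\mu(a)$, checks that $b\in J$, and samples the new position in the cell of $b$. If anything fails, the walk stays at $u$. Formally, put
\[
P(u,e,u')=\sigma_a\,\frac{w_{ab}}{\mu(a)}\,J_b\,\sigma_{u'}
\qquad\text{for }e=(a,b),\ u\in A(a),\ u'\in A(b).
\]
Staying has the label $\circ$, which is its own reverse. Its weight $P(u,\circ,u)$ is one minus the total weight of the moves from $u$. All other weights are zero. We write $P(u,e)$ for the sum over $u'$, and $P^\tau(u,z)$ for the entries of the $\tau$th power of the matrix $\bigl(\sum_eP(u,e,u')\bigr)_{u,u'}$.

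All weights are $\succeq0$. For the label $\circ$, this follows from Claim~\ref{cl:sampler}(i) and the identity
\[
P(u,\circ,u)=1-s_{A(u)}+\sum_{a\in A(u)}\sigma_a\Bigl(1-\sum_{b:\,ab\in F}\frac{w_{ab}}{\mu(a)}\,J_b\,s_{A(b)}\Bigr).
\]
By Claim~\ref{cl:sampler}(ii), for $e=(a,b)$, $u\in A(a)$ and $u'\in A(b)$,
\begin{equation}\label{eq:balance}
\mu(u)J_u\,P(u,e,u')\equiv w_{ab}\,J_aJ_b\,\sigma_u\sigma_{u'}\equiv\mu(u')J_{u'}\,P(u',\bar e,u).
\end{equation}
The two outer expressions also agree for $e=\circ$. Summing over $u$ and $e$ shows that $\mu(u)J_u$ is stationary for the walk, modulo the axioms.

A cell elects its leader by sampling a start and walking for a uniformly random time below $R$. Define
\[
\Lambda_A(z)=\frac1R\sum_{\tau=0}^{R-1}\sum_{u\in A}\sigma_u\,P^\tau(u,z).
\]
Then $\Lambda_A(z)\succeq0$ and $\sum_z\Lambda_A(z)=s_A$. For each vertex $v$ and each arc $e=(a,b)$, define vectors in $\mathbb R_{\ge0}^V$ by
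\[
y_v(z)=\rE\bigl[J_v\,\Lambda_{A(v)}(z)\bigr],\qquad
y_e(z)=\rE\bigl[J_aJ_b\,s_{A(b)}\,\Lambda_{A(a)}(z)\bigr].
\]
Expanding the polynomials computes these vectors in time $n^{O(D)}$.

\begin{claim}\label{cl:gradient}
$\displaystyle\sum_{ab\in F}w_{ab}\,\|y_{(a,b)}-y_{(b,a)}\|_1\le 6W/L^2$.
\end{claim}
\begin{proof}
Let $g_z(e)$ be the sign of $y_e(z)-y_{\bar e}(z)$, and let $g_z(\circ)=0$. Then $g_z(\bar e)=-g_z(e)$. For $0\le\tau\le R$, define
\[
\alpha_\tau=\frac1{\mu(V)}\sum_{z,u,e}g_z(e)\;\rE\bigl[\mu(u)J_u\,P(u,e)\,P^\tau(u,z)\bigr].
\]
The sum in the claim equals $\sum_{\text{arcs }e}w_e\sum_zg_z(e)y_e(z)$. By the first relation in \eqref{eq:balance}, this is
\begin{equation}\label{eq:avg}
\frac{\mu(V)}R\sum_{\tau=0}^{R-1}\alpha_\tau .
\end{equation}

Consider a walk $U_R,U_{R-1},\dots,U_0$ with labels $e_R,\dots,e_1$, together with one extra step, labelled $e'_\tau$, from each $U_\tau$ with $\tau\ge1$. Give this outcome the weight
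\[
\frac1{\mu(V)}\;\rE\Bigl[\mu(U_R)J_{U_R}\prod_{\tau=1}^RP(U_\tau,e_\tau,U_{\tau-1})\,P(U_\tau,e'_\tau)\Bigr].
\]
The weights are nonnegative, and they sum to one because $\rE[J_v]=1$. We therefore have a genuine probability distribution. Write $\mathbf E$ for its expectation, and put
\[
B_z=\sum_{\tau=1}^R\bigl(g_z(e'_\tau)-g_z(e_\tau)\bigr).
\]

Reveal the outcome in decreasing order of $\tau$. Given $U_\tau$ and everything before it, the labels $e_\tau$ and $e'_\tau$ are exchangeable. Indeed, after the later steps are summed out, they enter the weight only through the factor $P(U_\tau,e_\tau)P(U_\tau,e'_\tau)$. So for each fixed $z$, the sum $B_z$ consists of $R$ martingale differences in $[-2,2]$. Hoeffding's lemma gives $\mathbf E\exp(\lambda B_z)\le\exp(2\lambda^2R)$. Summing over $z$ and optimizing $\lambda$,
\[
\mathbf E\,B_{U_0}\le\mathbf E\max_zB_z\le2\sqrt{2R\ln n}.
\]

We now compute the left side. Summing out the other extra steps and using stationarity gives $\mathbf E\,g_{U_0}(e'_\tau)=\alpha_\tau$. If we also reverse the step $e_\tau$ by \eqref{eq:balance}, we get $\mathbf E\,g_{U_0}(e_\tau)=-\alpha_{\tau-1}$. In particular $|\alpha_\tau|\le1$ for all $\tau$, and
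\[
\mathbf E\,B_{U_0}=2\sum_{\tau=0}^{R-1}\alpha_\tau+\alpha_R-\alpha_0 .
\]
Hence \eqref{eq:avg} is at most $3W(\sqrt{2R\ln n}+1)/R\le6W/L^2$.
\end{proof}

\begin{claim}\label{cl:leaders}
The vectors $y_v$ satisfy:
\begin{enumerate}
\item[(i)] $\|y_v\|_1\ge3/4$;
\item[(ii)] $y_v(z)\le K_{vz}^q$;
\item[(iii)] $\sum_{uv\in E}w_{uv}\|y_u-y_v\|_1=O(q)\,\cost(K)$.
\end{enumerate}
\end{claim}
\begin{proof}
For (i), Claim~\ref{cl:sampler}(iii) gives $\|y_v\|_1=\rE[J_vs_{A(v)}]\ge1-L^{-2}$.

For (ii), expand $\Lambda_A(z)$ over labelled walks. Each term contains the factor $\sigma_z$, either from the start or from the last move, and so it contains $J_z$. Thus $\Lambda_A(z)\equiv J_z\Lambda_A(z)\preceq J_z$. Now apply \eqref{eq:mom}.

For (iii), first let $u$ and $v$ lie in one cell. They use the same $\Lambda_A$, and $J_u-J_v=J_u(1-J_v)-J_v(1-J_u)$. By \eqref{eq:mom}, $\|y_u-y_v\|_1\le2q\,d(u,v)$.

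Next let $e=(a,b)$ be an arc. Then $y_a\ge y_e$ coordinatewise, and
\[
\|y_a-y_e\|_1\le\rE[J_a(1-J_b)]+\rE[J_b(1-s_{A(b)})]\le q\,d(a,b)+L^{-2}.
\]
The same bound holds for $\|y_b-y_{\bar e}\|_1$. With Claim~\ref{cl:gradient}, the sum in (iii) is at most $2q\,\cost(K)+8W/L^2$. Claim~\ref{cl:cells} completes the proof.
\end{proof}

\subsection{From leaders to a partition}

\begin{theorem}\label{thm:round}
Given a kernel $K$, we can find in quasi-polynomial time either a refutation of $K$, or a partition into parts of size at most $4t\,(4t)^{1/h}$ that cuts weight $O(h)\,\cost(K)$.
\end{theorem}
\begin{proof}
It remains to round the vectors $y_v$. Let $\theta$ be the largest integer power of two with $(2\theta)^h\le1/(4t)$, so that $1/\theta\le4(4t)^{1/h}$. Let $\chi$ be $0$ on $[0,\theta]$, $1$ on $[2\theta,1]$, and linear in between. We discard distant leaders by setting
\[
\hat y_v(z)=y_v(z)\,\chi(K_{vz}).
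\]
By Claim~\ref{cl:leaders}(ii) and \eqref{eq:basic}, this removes mass at most $(2\theta)^{q-1}t\le1/4$. Hence $\|\hat y_v\|_1\ge1/2$.

For any $u,v,z$,
\[
|\hat y_u(z)-\hat y_v(z)|\le|y_u(z)-y_v(z)|+\min\{y_u(z),y_v(z)\}\,|\chi(K_{uz})-\chi(K_{vz})|.
\]
The last factor is at most $d(u,v)/\theta$. It vanishes unless $\min\{K_{uz},K_{vz}\}<2\theta$, and in that case $\min\{y_u(z),y_v(z)\}\le(2\theta)^{q-1}K_{uz}$. Summing over $z$ gives
\[
\|\hat y_u-\hat y_v\|_1\le\|y_u-y_v\|_1+d(u,v)/2 .
\]

Now we use correlated sampling. Repeatedly pick $z\in V$ and $r\in(0,1]$ uniformly, and form a new part from the unassigned vertices with $\hat y_v(z)\ge r$. All vertices are assigned after $O(n\log n)$ rounds in expectation. Each part lies in a set $\{v:K_{vz}>\theta\}$, so its size is at most $t/\theta$. Looking at the first round that assigns $u$ or $v$, we see that they are separated with probability
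\[
\frac{\|\hat y_u-\hat y_v\|_1}{\sum_z\max\{\hat y_u(z),\hat y_v(z)\}}\le2\|\hat y_u-\hat y_v\|_1 .
\]
By Claim~\ref{cl:leaders}(iii), the expected weight cut is $O(h)\,\cost(K)$. We repeat until the weight is at most twice this bound. The running time follows from $D=O(L^5\log n)$.
\end{proof}

\section{Approximation for Partitioning and Small Set Expansion}\label{sec:part}

\subsection{Combining replicas with the SDP}

Replicas are cheap when the parts may be much larger than $t$. The rounding of~\cite{KNS09} is cheap when the graph is not much larger than $t$. We apply them in that order.

\begin{claim}\label{cl:both}
Given a kernel $K$, we can find in quasi-polynomial time either a refutation of $K$, or a partition into parts of size at most $3t$ that cuts weight $O(L^{2/3})\,\cost(K)$.
\end{claim}
\begin{proof}
Apply Theorem~\ref{thm:round} with $h=\lceil L^{2/3}\rceil$. If it returns a partition, then $K$ is positive semidefinite and satisfies \eqref{eq:basic}.

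Consider a part $C$ with $|C|>3t$, and let $k=\lfloor|C|/t\rfloor\ge3$. Then $\log|C|=O(L)$ and $\log k=O(L^{1/3})$. Take vectors whose Gram matrix is the restriction of $K$ to $C$. Their squared distances are $2d$. For $u\in S\subseteq C$,
\[
\sum_{v\in S}d(u,v)\ge|S|-t\ge|S|-|C|/k .
\]
So Theorem~\ref{thm:kns} applies. It splits $C$ into parts of size at most $2|C|/k\le3t$, and cuts weight $O(\sqrt{L\cdot L^{1/3}})$ times the cost of $K$ inside $C$. Sum over the parts $C$.
\end{proof}

\subsection{Finding a kernel that can be rounded}

Our LP depends on the cells, which depend on $K$. We resolve this circularity by letting the ellipsoid method propose the kernels.

\begin{theorem}\label{thm:slack}
Let $(\beta,\rho)$ be either $(3t,L^{2/3})$ or $(4t(4t)^{1/h},h)$. In quasi-polynomial time we can find:
\begin{enumerate}
\item[(a)] a partition into parts of size at most $\beta$ that cuts weight $O(\rho)\,\OPT(t)$;
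\item[(b)] a nonempty set $S$ with $|S|\le\beta$ and $w(\partial S)\le O(\rho)\,\phi(t)\,|S|$.
\end{enumerate}
\end{theorem}
\begin{proof}
(a) For a bound $B$, consider the convex hull of the kernels of partitions that have parts of size at most $t$ and cut weight at most $B$. Run the ellipsoid method on this polytope. A query that is not a kernel, or that costs more than $B$, is separated directly. To any other query we apply Claim~\ref{cl:both} or Theorem~\ref{thm:round}. A refutation separates the query from the polytope. A partition cuts weight $O(\rho)B$, and we stop.

If $B\ge\OPT(t)$, the polytope is nonempty, so the run must stop with a partition. We try $B=0,1,2,4,\dots$ in turn.

(b) For a bound $\varphi$, use the convex hull of the matrices $\one_C\one_C^\top/|C|$ with $0<|C|\le t$ and $w(\partial C)\le\varphi|C|$. Let $X$ be a symmetric query with diagonal $\xi$. We can separate it directly unless
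\[
0\le X_{uv}\le\xi_u,\qquad\sum_v\xi_v=1,\qquad\sum_{uv\in E}w_{uv}(\xi_u+\xi_v-2X_{uv})\le\varphi .
\]
On the support of $\xi$, define the kernel $K_{uv}=X_{uv}/\max\{\xi_u,\xi_v\}$. For $r>0$ let $V_r=\{v:\xi_v\ge r\}$, and let $\cost_r(K)$ be the cost of $K$ in $G[V_r]$.

An edge $uv$ contributes at most
\[
w_{uv}\bigl(|\xi_u-\xi_v|+\max\{\xi_u,\xi_v\}-X_{uv}\bigr)\le2w_{uv}(\xi_u+\xi_v-2X_{uv})
\]
to $\int_0^\infty\bigl(w(\partial V_r)+\cost_r(K)\bigr)\,dr$. Since $\int_0^\infty|V_r|\,dr=1$, some nonempty $V_r$ satisfies
\[
w(\partial V_r)+\cost_r(K)\le2\varphi|V_r|.
\]
Apply Claim~\ref{cl:both} or Theorem~\ref{thm:round} to $G[V_r]$ and the restriction of $K$. (If $|V_r|\le t$, simply return $V_r$.)

If we get a partition of $V_r$, its parts have total boundary $O(\rho)\varphi|V_r|$ in $G$. One of them has expansion $O(\rho)\varphi$, and we stop.

If we get a refutation $M$, put $M'_{uv}=M_{uv}/\max\{\xi_u,\xi_v\}$ for $u,v\in V_r$, and zero elsewhere. Then $\langle M',X\rangle=\langle M,K\rangle<0$. For $|C|\le t$, let $C_\lambda=\{v\in C\cap V_r:1/\xi_v\ge\lambda\}$. We have
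\[
\langle M',\one_C\one_C^\top\rangle=\int_0^\infty\langle M,\one_{C_\lambda}\one_{C_\lambda}^\top\rangle\,d\lambda\ge0 .
\]
So $M'$ separates $X$ from the polytope. As before, the run succeeds once $\varphi\ge\phi(t)$. We try $\varphi=0,1/n,2/n,4/n,\dots$ in turn.
\end{proof}

\subsection{Removing the slack in size}

A step function $f$ tolerates no oversized part. To remove the factor $3$, we need balanced cuts whose balance is not relaxed.

\begin{lemma}\label{lem:balanced}
Let $H$ have $N$ vertices, and let $1\le m\le N/3$. Among cuts with at least $m$ vertices on each side, we can find one within a factor $O(\log^{2/3}N)$ of the lightest, in quasi-polynomial time.
\end{lemma}
\begin{proof}
See Appendix~\ref{app:proofs}.
\end{proof}

\begin{theorem}\label{thm:exact}
For every $t\ge2$, we can find in quasi-polynomial time a partition into parts of size at most $t$ that cuts weight $O(\log^{2/3}t)\,\OPT(t)$.
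\end{theorem}
\begin{proof}
Start with parts of size at most $3t$, using Theorem~\ref{thm:slack}(a). For a part $C$ of size $N>t$, put $m=\min\{N-t,\lfloor N/3\rfloor\}$.

An optimal partition divides $C$ into pieces of size at most $t$. Some union of these pieces has between $m$ and $N-m$ vertices. To see this, take a single piece of size at least $m$ if there is one. Otherwise add pieces until the size first reaches $m$; it is then below $2m$.

Lemma~\ref{lem:balanced} therefore splits $C$ into sides of size at most $\max\{t,\lceil2N/3\rceil\}$. It pays $O(\log^{2/3}t)$ times the weight that the optimal partition cuts inside $C$. One round over all oversized parts thus costs $O(\log^{2/3}t)\,\OPT(t)$. Three rounds reduce the largest size from $3t$ to at most $2t$, then $\lceil4t/3\rceil$, then $t$.
\end{proof}

\begin{remark}
For $k$-balanced partitioning, take $t=n/k$ and keep merging two parts of size at most $t$. This gives at most $k$ parts of size at most $2n/k$, with ratio $O(\log^{2/3}(n/k))$.
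\end{remark}

\section{The Generalized Cost Function}\label{sec:hc}

As in~\cite{CC17}, we compare trees one size threshold at a time. Let $w_T(t)$ be the weight of the edges with $\ell_T(e)>t$. The maximal clusters of size at most $t$ form a partition that cuts exactly these edges. Hence every tree satisfies
\begin{equation}\label{eq:levels}
w_T(t)\ge\OPT(t),\qquad
\cost_f(T)=f(1)\,w(E)+\sum_{t\ge1}\bigl(f(t+1)-f(t)\bigr)\,w_T(t).
\end{equation}

\begin{claim}\label{cl:nest}
For $t=1,\dots,n$, let $\mathcal P_t$ be a partition with parts of size at most $t$ that cuts weight $c_t$. Assume $\mathcal P_n=\{V\}$. In polynomial time we can build a tree $T$ with $w_T(t)\le4c_t$ for all $t$.
\end{claim}
\begin{proof}
For each integer $j\ge-1$, let $t_j$ be the least $t$ with $c_t\le2^j$. Let $\mathcal Q_j$ be the common refinement of $\mathcal P_{t_{-1}},\dots,\mathcal P_{t_j}$. These partitions are nested and eventually consist of singletons, so they define a tree $T$. Because weights are integers, $\mathcal Q_{-1}$ cuts weight zero, and $\mathcal Q_j$ cuts weight below $2^{j+1}$.

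Given $t$, take the least $j\ge-1$ with $c_t\le2^j$. Then $t_j\le t$, so $\mathcal Q_j$ has parts of size at most $t$. Every edge with $\ell_T(e)>t$ is therefore cut by $\mathcal Q_j$, and $w_T(t)\le4c_t$.
\end{proof}

\begin{theorem}\label{thm:hc}
In quasi-polynomial time we can compute a tree $T$ such that, for every nondecreasing $f\ge0$ and every tree $T'$,
\[
\cost_f(T)\le O(\log^{2/3}n)\,\cost_f(T').
\]
The implied constant is absolute.
\end{theorem}
\begin{proof}
Use singletons for $t=1$, the single part $V$ for $t=n$, and Theorem~\ref{thm:exact} for the other values of $t$. Claim~\ref{cl:nest} gives a tree with
\[
w_T(t)\le O(\log^{2/3}n)\,\OPT(t)\le O(\log^{2/3}n)\,w_{T'}(t)
\]
for all $t$. All coefficients in \eqref{eq:levels} are nonnegative, so the theorem follows.
\end{proof}

\begin{remark}
Slowly growing functions admit a constant factor. For $t\ge2$, Theorem~\ref{thm:slack}(a) with $h=2$ gives parts of size at most $8t^{3/2}\le t^5$ at cost $O(\OPT(t))$. The construction in Claim~\ref{cl:nest} then gives $w_T(t^5)=O(\OPT(t))$ for all $t$. Grouping the terms of \eqref{eq:levels} between consecutive fifth powers yields
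\[
\cost_f(T)\le O(1)\sum_ew_e\,f\bigl(\ell_{T'}(e)^5\bigr).
\]
For $f(x)=\ln(1+x)$ this is a constant-factor approximation in quasi-polynomial time. The polynomial-time bound of~\cite{CC17} for this function is $O(\log^{3/2}n)$.
\end{remark}

\section{Conclusion and Further Research}\label{sec:concl}

We showed that, in quasi-polynomial time, one hierarchy can be brought within $O(\log^{2/3}n)$ of the best flat partition at every cluster size. This covers all monotone versions of Dasgupta's objective, and the method gives the same ratio for small-set expansion.

The first open question is whether this ratio can be reached in polynomial time. The degree of our LP comes from the length of the walk and the number of sampling trials. The second is whether the exponent can be lowered to $1/2$. Ours balances $h$ against $\log t/\sqrt h$, and an improvement of either term would lower it. Finally, Lemma~\ref{lem:balanced} needs room to overshoot its target size. It does not cover Minimum Bisection, and we leave that extension open.

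\begin{thebibliography}{CKMM19}
\bibitem[ABS15]{ABS15} S. Arora, B. Barak, D. Steurer. Subexponential algorithms for unique games and related problems. \emph{J. ACM}, 2015.
\bibitem[AL08]{AL08} R. Andersen, K. Lang. An algorithm for improving graph partitions. \emph{SODA}, 2008.
\bibitem[ARV09]{ARV09} S. Arora, S. Rao, U. Vazirani. Expander flows, geometric embeddings and graph partitioning. \emph{J. ACM}, 2009.
\bibitem[BFK+14]{BFK14} N. Bansal, U. Feige, R. Krauthgamer, K. Makarychev, V. Nagarajan, J. Naor, R. Schwartz. Min-max graph partitioning and small set expansion. \emph{SIAM J. Comput.}, 2014.
\bibitem[Car85]{Car85} T. K. Carne. A transmutation formula for Markov chains. \emph{Bull. Sci. Math.}, 1985.
\bibitem[CC17]{CC17} M. Charikar, V. Chatziafratis. Approximate hierarchical clustering via sparsest cut and spreading metrics. \emph{SODA}, 2017.
\bibitem[CFLP00]{CFLP00} R. Carr, L. Fleischer, V. Leung, C. Phillips. Strengthening integrality gaps for capacitated network design and covering problems. \emph{SODA}, 2000.
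\bibitem[CKMM19]{CKMM19} V. Cohen-Addad, V. Kanade, F. Mallmann-Trenn, C. Mathieu. Hierarchical clustering: objective functions and algorithms. \emph{J. ACM}, 2019.
\bibitem[CKR04]{CKR04} G. Calinescu, H. Karloff, Y. Rabani. Approximation algorithms for the 0-extension problem. \emph{SIAM J. Comput.}, 2004.
\bibitem[CMM06]{CMM06} E. Chlamtac, K. Makarychev, Y. Makarychev. How to play unique games using embeddings. \emph{FOCS}, 2006.
\bibitem[Das16]{Das16} S. Dasgupta. A cost function for similarity-based hierarchical clustering. \emph{STOC}, 2016.
\bibitem[ENRS99]{ENRS99} G. Even, J. Naor, S. Rao, B. Schieber. Fast approximate graph partitioning algorithms. \emph{SIAM J. Comput.}, 1999.
\bibitem[GLS88]{GLS88} M. Gr\"otschel, L. Lov\'asz, A. Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.
\bibitem[KL12]{KL12} T. C. Kwok, L. C. Lau. Finding small sparse cuts by random walk. \emph{RANDOM}, 2012.
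\bibitem[KNS09]{KNS09} R. Krauthgamer, J. Naor, R. Schwartz. Partitioning graphs into balanced components. \emph{SODA}, 2009.
\bibitem[KT02]{KT02} J. Kleinberg, \'E. Tardos. Approximation algorithms for classification problems with pairwise relationships. \emph{J. ACM}, 2002.
\bibitem[Lee19]{Lee19} E. Lee. Partitioning a graph into small pieces with applications to path transversal. \emph{Math. Program.}, 2019.
\bibitem[LNRW10]{LNRW10} G. Lin, C. Nagarajan, R. Rajaraman, D. Williamson. A general approach for incremental approximation and hierarchical clustering. \emph{SIAM J. Comput.}, 2010.
\bibitem[Ope26a]{Ope26a} OpenAI. Constant-factor hardness of uniform sparsest cut. Preprint, github.com/openai/math, 2026.
\bibitem[Ope26b]{Ope26b} OpenAI. Near-square-root logarithmic integrality gaps for uniform sparsest cut. Preprint, github.com/openai/math, 2026.
\bibitem[OS19]{OS19} R. O'Donnell, T. Schramm. Sherali--Adams strikes back. \emph{CCC}, 2019.
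\bibitem[OT12]{OT12} S. Oveis Gharan, L. Trevisan. Approximating the expansion profile and almost optimal local graph clustering. \emph{FOCS}, 2012.
\bibitem[Pey08]{Pey08} R. Peyre. A probabilistic approach to Carne's bound. \emph{Potential Anal.}, 2008.
\bibitem[R\"ac08]{Rac08} H. R\"acke. Optimal hierarchical decompositions for congestion minimization in networks. \emph{STOC}, 2008.
\bibitem[RP17]{RP17} A. Roy, S. Pokutta. Hierarchical clustering via spreading metrics. \emph{JMLR}, 2017.
\bibitem[SA90]{SA90} H. Sherali, W. Adams. A hierarchy of relaxations between the continuous and convex hull representations for zero-one programming problems. \emph{SIAM J. Discrete Math.}, 1990.
\end{thebibliography}

\appendix

\section{Preliminaries}\label{app:prelim}

We use three published results. The two randomized algorithms can be repeated until their output meets the stated bound relative to the SDP value.

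\begin{theorem}[\cite{KNS09}]\label{thm:kns}
Let $H$ be a weighted graph on $N$ vertices, and let $k\ge2$ be an integer. Suppose vectors $b_v$ are given such that $d(u,v)=\frac12\|b_u-b_v\|^2$ obeys the triangle inequality and
\[
\sum_{v\in S}d(u,v)\ge|S|-N/k\qquad\text{whenever }u\in S\subseteq V(H).
\]
In expected polynomial time one can partition $H$ into parts of size at most $2N/k$, cutting weight $O(\sqrt{\log N\log k})\sum_{uv}w_{uv}d(u,v)$.
\end{theorem}

\begin{theorem}[\cite{ARV09}]\label{thm:arv}
In a weighted graph on $N$ vertices, one can find in expected polynomial time a nonempty set $U$ with $|U|\le N/2$ and $w(\partial U)\le O(\sqrt{\log N})\,\phi(N/2)\,|U|$.
\end{theorem}

\paragraph{The ellipsoid method \cite[Chapter 6]{GLS88}.}
Suppose a polytope has vertices of encoding length at most $\nu$, and we have a strong separation oracle for it. The ellipsoid method finds a point of the polytope or proves it empty, in oracle-polynomial time in $\nu$ and the dimension. In particular, if the polytope is nonempty, a procedure that either separates the query or stops must stop within that time.

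In our application, the refutations from the LP can be taken as basic dual solutions. The constraint matrix depends only on the cells and the weights, since $K$ appears only on the right-hand side. These refutations therefore have a fixed quasi-polynomial length. All other checks, and the passage from $M$ to $M'$, take time polynomial in their inputs. The whole run takes quasi-polynomial time.

\section{Omitted Proofs}\label{app:proofs}

\begin{proof}[Proof of Claim~\ref{cl:cells}]
We follow~\cite{CKR04}. Choose $r$ uniformly in $[\Delta/4,\Delta/2]$ and order $V$ at random. Assign each vertex to the first vertex within distance $r$ of it. The resulting cells have diameter at most $\Delta$.

Fix $u$ and $v$. At most $4t$ vertices lie within distance $\Delta/2$ of $\{u,v\}$. List them by distance to this pair. For the $j$th of them to be the center that separates $u$ from $v$, the radius must fall in an interval of length at most $d(u,v)$. That center must also precede the first $j-1$ vertices of the list in the random order. The separation probability is therefore at most
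\[
\frac{4d(u,v)}{\Delta}\,(1+\ln4t)=O(qL^2)\,d(u,v).
\]
Repeat until $W$ is at most twice the resulting bound on its expectation.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:balanced}]
Let $S^*$ be an optimal side, with $m\le|S^*|\le N/2$, and put $\rho=\log^{2/3}N$. If $w(\partial S^*)=0$, a subset-sum computation on the connected components finds an optimal cut. Otherwise guess a power of two $B$ with $w(\partial S^*)\le B<2w(\partial S^*)$.

The algorithm will also guess $O(\log N)$ integers between $1$ and $N$. We try all guesses and return the lightest feasible cut, so it is enough to analyze the correct ones. We maintain a set $S$ with $|S|<m$, initially empty. Its \emph{deficit} is $r=m-|S|$.

\emph{A phase.} Guess $s=|S^*\setminus S|$, and note that $s\ge r$. We repeatedly move a set $U$ from $H'=H-S$ into $S$. We stop when at least $s/2$ vertices have been moved or $|S|\ge m$.

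While the phase runs, $H'$ has more than $2N/3$ vertices. The set $S^*\setminus S$ has between $s/2$ and $s$ vertices, and its boundary in $H'$ has weight at most $B$. At least $N/6\ge s/3$ vertices of $H'$ lie outside it.

If $s\le N/12$, we obtain $U$ from Theorem~\ref{thm:slack}(b) with $t=s$ and $\beta=3s$. Otherwise we obtain it from Theorem~\ref{thm:arv}. In both cases $U$ has at most $6s$ vertices, contains at most half of $H'$, and has expansion $O(\rho B/s)$ in $H'$. So a phase increases $w(\partial S)$ by $O(\rho B)$.

If $|S|$ reaches $m$, at least $N/3\ge m$ vertices remain outside $S$, and the cut is feasible. We then say that the phase \emph{finishes}. A phase that does not finish at least halves the deficit, and it must have begun with $s<2r$.

\emph{A round.} Start from a set with boundary weight at most $4B$ and deficit $r_0$, and run up to five phases. If one of them finishes, we have a feasible cut of weight $O(\rho B)$.

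Otherwise, let $S_1$ be the set after four phases, and let $r\le r_0/16$ be its deficit. The fifth phase did not finish, so $|S^*\setminus S_1|<2r$. Since $|S^*|\ge|S_1|+r$, we also have $|S_1\setminus S^*|<r$. Hence $|S_1\triangle S^*|<3r$.

With one minimum cut computation, find $S_2$ minimizing
\[
w(\partial S_2)+\frac Br\,|S_2\triangle S_1|.
\]
The choice $S^*$ gives a value at most $4B$. Therefore $w(\partial S_2)\le4B$ and $|S_2\triangle S_1|\le4r$, which implies
\[
m-5r\le|S_2|\le m+3r\le N-m .
\]
If $|S_2|\ge m$, it is a feasible cut of weight at most $4B$. Otherwise we start the next round from $S_2$, whose deficit is at most $5r_0/16$.

The deficit is a positive integer, so the process ends within $O(\log N)$ rounds. Each round begins with boundary weight at most $4B$, so the final cut has weight $O(\rho B)$.
\end{proof}

\end{document}
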